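\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Continuous part of the density of states]{The continuous part of the density of states for supercritical percolation in every dimension and for the uniform random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density of states measure (DOSm) of bond percolation on $\Z^d$ has a nontrivial continuous part for every $d\ge2$ and every $p>p_c$. This answers a question of Bordenave, Sen, and Vir\'ag, whose proof for $d=2$ depends on planarity. The result follows from a finite-volume statement which, to our knowledge, is new for $d=2$ as well: for $p_c<p<1$, the expected number of \emph{simple} eigenvalues in a box is of the order of its volume. Both statements hold for the adjacency operator and for the graph Laplacian. As a second application of the method, we show that a uniformly random tree on $n$ vertices has, in expectation, order $n$ simple eigenvalues, and that its limiting spectral measure is not purely atomic.
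\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Atoms and continuous part of the density of states}\label{sec:intro}

In this article, we show that the density of states of two classical families of sparse random graphs is not exhausted by its atoms. The first is supercritical bond percolation on $\Z^d$, and the second is the uniform random tree. In both cases, small subgraphs carry finitely supported eigenfunctions and produce infinitely many atoms. The problem is to decide whether the masses of these atoms add up to one.

Fix $\kappa\in\R$. To a graph $G=(V,E)$ of bounded degree we associate the self-adjoint operator on $\ell^2(V)$ given by
\begin{equation}\label{eq:H}
(H_G\psi)(x)=\sum_{y\sim x}\psi(y)+\kappa\deg_G(x)\,\psi(x).
\end{equation}
For $\kappa=0$ this is the adjacency operator, and for $\kappa=-1$ it is the graph Laplacian, up to sign. If $G$ has $n<\infty$ vertices, we write $\mu_G$ for the probability measure giving mass $1/n$ to each eigenvalue of $H_G$, counted with multiplicity, and we set
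\[
s(G):=\#\{\lambda\in\R:\ \dim\ker(H_G-\lambda)=1\}.
\]
The \emph{continuous part} of a measure $\mu$ on $\R$ is $\mu^{\rm c}:=\mu-\sum_\lambda\mu(\{\lambda\})\delta_\lambda$.

\subsection{Summary of the results}\label{subsec:results}

The two models are the following.
\begin{description}
\item[{[H1]}] \emph{Percolation.} Let $d\ge2$, and let $p_c$ be the critical probability of bond percolation on $\Z^d$. Each edge is open with probability $p$, independently of the others. We denote by $G_\omega$ the graph of open edges, and by $G_L$ the subgraph that it induces on $\Lambda_L:=[-L,L]^d\cap\Z^d$. The \emph{density of states measure} (DOSm) is defined by
\[
\mu_p(f):=\E\,\langle\delta_0,f(H_{G_\omega})\delta_0\rangle .
\]
Comparison of moments shows that $\E\mu_{G_L}\to\mu_p$ weakly as $L\to\infty$.
\item[{[H2]}] \emph{The uniform random tree.} Let $T_n$ be uniformly distributed among the trees on $n$ labelled vertices, and let $\mu_{\rm tree}$ be any weak limit point of $\E\mu_{T_n}$.
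\end{description}
For the adjacency operator, the measures in [H2] are known to converge \cite{BES}. The limit is the expected spectral measure of the \emph{skeleton tree}, the local limit of $T_n$ \cite{Grimmett80}, which consists of a half-line with an independent Poisson$(1)$ Galton--Watson tree rooted at each vertex.

\begin{theorem}\label{thm:main}
Consider the model {\rm[H1]} with $p_c<p<1$. There exists $\gamma=\gamma(d,p)>0$ such that the following hold for every $\kappa\in\R$.
\begin{itemize}
\item[(i)] A positive proportion of the finite-volume eigenvalues is simple:
\[
\liminf_{L\to\infty}\frac{\E\, s(G_L)}{|\Lambda_L|}\ge\gamma .
\]
\item[(ii)] The DOSm has a nontrivial continuous part: $\mu_p^{\rm c}(\R)\ge\gamma$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:tree}
Consider the model {\rm[H2]}. There is an absolute constant $\gamma'>0$ such that, for every $\kappa\in\R$,
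\[
\liminf_{n\to\infty}\frac{\E\, s(T_n)}{n}\ge\gamma'
\qquad\text{and}\qquad
\mu_{\rm tree}^{\rm c}(\R)\ge\gamma' .
\]
\end{theorem}

\begin{remark}
These results concern the \emph{averaged} spectral measure. They make no assertion about the almost sure spectral type of $H_{G_\omega}$, since a continuous DOSm is compatible with Anderson localization.
\end{remark}

Two consequences of Theorem \ref{thm:main} are derived in section \ref{subsec:cor}:
\begin{enumerate}
\item In every dimension, the threshold for the appearance of a continuous part in $\mu_p$ is exactly $p_c$.
\item For $p>p_c$, almost surely, the finitely supported eigenfunctions do not form a complete system on the infinite cluster.
\end{enumerate}

\subsection{Previous work on atoms, continuous parts, and multiplicities}\label{subsec:previous}

For ergodic Schr\"odinger operators on the full lattice $\Z^d$, the DOSm has no atoms \cite{CS,DS}. The reason is a unique continuation property, which is lost on a percolation cluster. Kirkpatrick and Eggarter \cite{KE} observed that even the infinite cluster carries finitely supported eigenfunctions, and Chayes, Chayes, Franz, Sethna, and Trugman \cite{CCFST} showed that they give rise to a dense set of atoms. Veseli\'c \cite{Veselic} proved that all atoms arise from finitely supported eigenfunctions. For the basic spectral theory of percolation Laplacians we refer to Kirsch and M\"uller \cite{KM}.

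The closest earlier work is that of Bordenave, Sen, and Vir\'ag \cite{BSV}. They proved part (ii) of Theorem \ref{thm:main} for $d=2$ and $\kappa=0$, and asked whether it holds in all dimensions. Developing an idea of Kim and Shader \cite{KS}, they bound sums of multiplicities by means of a minor of $H_G-\lambda$ associated with a family of disjoint open crossings of a box. Planarity ensures that the competing families of crossings contribute with the same sign. For $d\ge3$ the crossings can permute their endpoints, and cancellations cannot be excluded in this way.

The same paper establishes a continuous part for supercritical Erd\H os--R\'enyi graphs and for unimodular trees with at least two ends. One-ended trees are left open, and the conclusion can fail for them: the canopy tree has a complete system of finitely supported eigenfunctions \cite{AW}. The skeleton tree is the basic random example with one end. Its atoms are dense \cite{BES}, and by a theorem of Salez \cite{Salez} they include every totally real algebraic integer. Its spectrum near zero was studied by Coste and Salez \cite{CoS}. To our knowledge, the existence of a continuous part has remained open both for this tree and for percolation with $d\ge3$.

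Simplicity of eigenvalues is known when more randomness is available. For potentials with absolutely continuous distribution, see the cyclicity results of Simon \cite{Simon} and of Jak\v si\'c and Last \cite{JL}, which are a model for our approach. For random graphs of growing degree, see Tao and Vu \cite{TV} and Luh and Vu \cite{LV}. In [H1] and [H2], by contrast, a positive proportion of the eigenvalues has macroscopic multiplicity.

\subsection{Outline of the paper}\label{subsec:outline}

Our proof shares its use of single-site, finite-rank perturbations with the scheme by which Hislop and Marx \cite{HM} estimated the dependence of the DOSm on the single-site distribution. They change one site at a time, control the average effect of each change by a finite-rank lemma, and use the finite range of $H^m$ to control the sum over the sites. Their estimates cannot be applied directly, because the total mass of the atoms is not a weakly continuous function of a measure. We work with a different quantity, the dimension of the cyclic subspace generated by a set of vertices.

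We start with a set of small positive density, for which this dimension is of the order of the volume, and thin it out scale by scale until a single vertex is left. The vertices are chosen so that they carry pendant paths of random lengths. The finite-rank lemma bounds the average loss of dimension at one vertex by a small multiple of a number of zeros of the Green function. The counting lemma, which comes from the finite range of $H^m$, bounds the total number of these zeros by the dimension itself. The \emph{relative} loss at each scale is therefore small, and it is summable over the scales.

Section \ref{sec:reduction} reduces the problem to counting simple eigenvalues and states the counting lemma, which is proved in Appendix \ref{app:counting}. Section \ref{sec:quant} contains a lower bound for $s(G)$ on general graphs, and section \ref{sec:finite-rank} proves the finite-rank lemma. Theorems \ref{thm:main} and \ref{thm:tree} are deduced in section \ref{sec:appl}. Section \ref{sec:ext} discusses the scope of the method.

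\section{Simple eigenvalues, cyclic subspaces, and the continuous part}\label{sec:reduction}

\subsection{Reduction to finite volume}

Let $G^{(n)}$ be random graphs with $n$ vertices, where $n$ runs through an infinite set. We call the sequence \emph{hyperfinite} if for every $\eta>0$ there is an $R$ with the following property. For all large $n$, one can delete at most $\eta n$ vertices from any realization of $G^{(n)}$, so that the remaining components have at most $R$ vertices and the remaining vertices have degree at most $R$ in $G^{(n)}$.

Both models are hyperfinite. In [H1], delete the vertices having a coordinate divisible by a large integer. In [H2], root the tree and repeatedly cut off the subtree of a deepest vertex whose subtree has more than $R$ vertices. Delete the at most $n/R$ vertices at which a cut was made, together with the at most $2n/R$ vertices of degree greater than $R$.

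\begin{lemma}\label{lem:reduction}
If $G^{(n)}$ is hyperfinite and $\E\mu_{G^{(n)}}\to\mu$ weakly, then
\[
\mu^{\rm c}(\R)\ge\limsup_{n\to\infty}\frac{\E\, s(G^{(n)})}{n}.
\]
\end{lemma}

\begin{proof}
Fix a finite set $F\subset\R$ and $\eta>0$. Let $H'$ be the principal submatrix of $H=H_{G^{(n)}}$ on the remaining vertices. Its eigenvalues lie in a finite set $F'$ depending only on $R$ and $\kappa$. Choose $\epsilon>0$ so that the intervals $(\lambda-\epsilon,\lambda)$ and $(\lambda,\lambda+\epsilon)$, $\lambda\in F$, do not meet $F'$. By Cauchy interlacing, each of them contains at most $\eta n$ eigenvalues of $H$. Hence at least $s(G^{(n)})-|F|(1+2\eta n)$ eigenvalues lie in the closed set of points at distance at least $\epsilon$ from $F$. The portmanteau theorem gives
\[
\mu(\R\setminus F)\ge\limsup_{n\to\infty}\frac{\E\, s(G^{(n)})}{n}-2\eta|F| .
\]
Let $\eta\to0$, and then let $F$ increase to the set of atoms of $\mu$.
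\end{proof}

\subsection{Cyclic subspaces}

For the rest of this section, $G=(V,E)$ is a fixed finite graph and $H=H_G$. For $B\subseteq V$, let
\[
Z(B):=\operatorname{span}\{H^m\delta_b:\ b\in B,\ m\ge0\},\qquad z(B):=\dim Z(B).
\]
The space $Z(B)$ is the direct sum of the projections of $\operatorname{span}\{\delta_b: b\in B\}$ onto the eigenspaces of $H$. Therefore
\begin{equation}\label{eq:z}
z(B)=\sum_{\lambda}\dim\{\psi|_B:\ \psi\in\ker(H-\lambda)\}.
\end{equation}
For $x\in V$ we introduce two sets of real energies:
\begin{align*}
\cE(x|B)&:=\{\lambda:\ \text{there is $\psi$ with }(H-\lambda)\psi=0,\ \psi|_B=0,\ \psi(x)\ne0\},\\
\cT(x|B)&:=\{\lambda:\ \text{there is $\psi$ with }(H-\lambda)\psi=\delta_x,\ \psi|_B=0\}.
\end{align*}
The first consists of the eigenvalues with an eigenvector that is seen from $x$ but not from $B$. The elements of the second are \emph{transmission zeros}: a source at $x$ admits a response that vanishes on $B$.

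When $B$ is enlarged to $B\cup X$, the term of \eqref{eq:z} indexed by $\lambda$ increases by
\[
\dim\{\psi|_X:\ \psi\in\ker(H-\lambda),\ \psi|_B=0\}\le\#\{x\in X:\ \lambda\in\cE(x|B)\}.
\]
Summing over $\lambda$, we obtain for all $X,B\subseteq V$
\begin{equation}\label{eq:subadd}
z(X)\le z(B\cup X)\le z(B)+\sum_{x\in X}|\cE(x|B)| .
\end{equation}

\subsection{Finite range and the counting lemma}

Let $\dist$ be the graph distance in $G$. We say that $X\subseteq V$ is \emph{matched} to $B$ by an injection $\beta:X\to B$ if all the distances $\dist(x,\beta(x))$ are finite and
\begin{equation}\label{eq:matched}
\sum_{x\in X}\dist\big(x,\beta(\pi(x))\big)>\sum_{x\in X}\dist(x,\beta(x))
\end{equation}
for every permutation $\pi\neq\mathrm{id}$ of $X$. The sets $X$ and $B$ are allowed to intersect.

\begin{lemma}\label{lem:matched}
Let $\beta:X\to B$ be a map with all $\dist(x,\beta(x))$ finite. Then $X$ is matched to $B$ by $\beta$ in each of the following cases.
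\begin{itemize}
\item[(i)] $\dist(x,\beta(x))<\dist(x,\beta(y))$ for all distinct $x,y\in X$.
\item[(ii)] $G$ is a tree, and the paths $P_x$ from $x$ to $\beta(x)$ are pairwise vertex-disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases $\beta$ is injective, and in case (i) the inequality \eqref{eq:matched} is immediate. In case (ii), let $P'_y$ be the path from $y$ to $\beta(\pi(y))$. An edge $e$ of $P_x$ splits the tree into two sides, and every other $P_y$ lies within one side. The side containing $x$ thus contains one more element of $X$ than of $\beta(X)$, so some $P'_y$ uses $e$. Moreover, if $\pi(y)\ne y$, then $P_y'$ joins the disjoint paths $P_y$ and $P_{\pi(y)}$, so it uses an edge belonging to none of the $P_x$. This proves \eqref{eq:matched}.
\end{proof}

\begin{lemma}[Counting lemma]\label{lem:counting}
If $X$ is matched to $B$ by $\beta$, then
\begin{equation}\label{eq:counting}
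\sum_{x\in X}|\cT(x|B)|+\sum_{x\in X}\big(1+\dist(x,\beta(x))\big)\le z(B).
\end{equation}
\end{lemma}

The proof is given in Appendix \ref{app:counting}. The bound on the second sum is a form of the path-matching bound of \cite{KS,BSV}, and we need it only at the smallest scale. The bound on the first sum is used at every scale.

\section{A quantitative lower bound on the number of simple eigenvalues}\label{sec:quant}

Let $k\ge3$ and $t\ge1$ be integers, and put $\ell:=k^2t$. A \emph{shape of order $t$} is a $k$-tuple of integers $\sigma=(a_1,\dots,a_k)$ with
\begin{equation}\label{eq:shape}
(i-1)t<a_i\le it\quad(1\le i<k),\qquad a_1+\dots+a_k=\ell .
\end{equation}
There are $q:=t^{k-1}$ shapes, and each has $a_k\ge kt$. To attach a \emph{spider} of shape $\sigma$ at a vertex $x$, we add $k$ new disjoint paths with $a_1,\dots,a_k$ vertices, called the \emph{legs}, and join one end of each to $x$ by an edge. We call $x$ the \emph{center} of the spider. The number of added vertices, the number of added edges, and the degree of $x$ do not depend on the shape.

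We consider the following situation, with $k$ fixed.
\begin{description}
\item[{[H3]}] $G$ is a random graph with $n$ vertices, and $\cF$ is a $\sigma$-algebra. Conditionally on $\cF$, and up to relabelling vertices other than the centers, $G$ is obtained from a fixed graph by attaching spiders of fixed orders at fixed distinct centers, with independent and uniformly distributed shapes. Furthermore, $B_i,B_{i+1},\dots,B_J$ are $\cF$-measurable sets of centers such that, for deterministic numbers $t_j\ge2$ and $K_j$:
\begin{itemize}
\item[(a)] the spiders with centers in $B_j$ have order $t_j$;
\item[(b)] for $j<J$, the set $B_j$ is a union of at most $K_j$ sets, each matched to $B_{j+1}$;
\item[(c)] $|B_J|\le1$.
\end{itemize}
\end{description}
We write
\begin{equation}\label{eq:param}
\ell_j:=k^2t_j,\qquad q_j:=t_j^{k-1},\qquad \xi_j:=q_j^2\ell_j,\qquad
\Pi:=\prod_{j=i}^{J-1}\Big(1+\frac{K_j}{q_j-1}\Big).
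\end{equation}

\begin{theorem}\label{thm:abstract}
Under hypothesis {\rm[H3]},
\begin{equation}\label{eq:abstract}
\E\, s(G)\ge\frac{\E\, z(B_i)}{\Pi}-\sum_{j=i}^{J}\xi_j\,\E|B_j|-\frac{n}{q_J}.
\end{equation}
\end{theorem}

The proof requires an estimate on the effect of a single spider.

\begin{lemma}[Finite-rank lemma]\label{lem:finite-rank}
Let $G_0$ be a finite graph, $x$ a vertex of $G_0$, and $B$ a set of vertices of $G_0$. Let $G$ be obtained by attaching at $x$ a spider of order $t\ge2$ and uniformly random shape. Let $n$ be the number of vertices of $G$, and put $\xi:=q^2\ell$. Then
\begin{itemize}
\item[(i)] $\displaystyle \E|\cE(x|B)|\le\frac{\E|\cT(x|B)|}{q-1}+\xi$;
\item[(ii)] $\displaystyle \E\, s(G)\ge\E\, z(\{x\})-\frac nq-\xi$.
\end{itemize}
\end{lemma}

We prove this lemma in section \ref{sec:finite-rank}, and first show how it implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
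1. Let $i\le j<J$ and $x\in B_j$. We condition on $\cF$ and on the shapes of all the other spiders, apply Lemma \ref{lem:finite-rank}(i), and then average over those shapes. This gives
\[
\E\big[\,|\cE(x|B_{j+1})|\ \big|\ \cF\,\big]\le\frac{1}{q_j-1}\,\E\big[\,|\cT(x|B_{j+1})|\ \big|\ \cF\,\big]+\xi_j .
\]

\noindent
2. By (b) and Lemma \ref{lem:counting}, every realization of $G$ satisfies
\[
\sum_{x\in B_j}|\cT(x|B_{j+1})|\le K_j\,z(B_{j+1}).
\]
We sum the estimate of step 1 over the $\cF$-measurable set $B_j$ and use \eqref{eq:subadd}, obtaining
\begin{equation}\label{eq:recursion}
\E\, z(B_j)\le\Big(1+\frac{K_j}{q_j-1}\Big)\E\, z(B_{j+1})+\xi_j\,\E|B_j| .
\end{equation}

\noindent
3. Iteration of \eqref{eq:recursion} yields
\[
\E\, z(B_i)\le\Pi\Big(\E\, z(B_J)+\sum_{j=i}^{J-1}\xi_j\,\E|B_j|\Big).
\]
If $B_J=\emptyset$, then $z(B_J)=0$. Otherwise $B_J$ is a single center, and Lemma \ref{lem:finite-rank}(ii) applies after conditioning as in step 1. Hence $\E\, s(G)\ge\E\, z(B_J)-n/q_J-\xi_J\E|B_J|$, and \eqref{eq:abstract} follows.
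\end{proof}

\section{Proof of the finite-rank lemma}\label{sec:finite-rank}

Once its legs are eliminated, a spider acts as an energy-dependent rank-one perturbation at its center. Step 3 below is a variant of the Aronszajn--Donoghue argument \cite{Donoghue}, by which different coupling constants produce different eigenvalues. We indicate dependence on the shape by a subscript $\sigma$.

\begin{proof}[Proof of Lemma \ref{lem:finite-rank}]
1. The block of $H_\sigma$ on a leg with $a$ vertices is the $a\times a$ Jacobi matrix $A_a$ with off-diagonal entries $1$ and diagonal $(2\kappa,\dots,2\kappa,\kappa)$. Here the first vertex is the neighbor of $x$. Define the rational functions
\[
g_a(w):=\langle \delta_1,(w-A_a)^{-1}\delta_1\rangle,\qquad v_\sigma:=g_{a_1}+\dots+g_{a_k}.
\]
Suppose that $\lambda$ is not an eigenvalue of $A_a$. Then, given $\psi(x)$, the equations $(H_\sigma-\lambda)\psi=0$ at the vertices of the leg have the unique solution $\psi(x)(\lambda-A_a)^{-1}\delta_1$. Its value at the neighbor of $x$ is $g_a(\lambda)\psi(x)$.

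\smallskip\noindent
2. We claim that $v_\sigma\ne v_{\sigma'}$ for $\sigma\ne\sigma'$. The coefficient of $w^{-m-1}$ in the expansion of $g_a$ at infinity is a weighted count of closed walks of length $m$ from the first vertex, a pause being weighted by the diagonal entry. For $a<a'$, the walks that distinguish $A_a$ from $A_{a'}$ either pause at vertex $a$ or visit vertex $a+1$. The shortest walk of each kind is unique, and their lengths are $2a-1$ and $2a$. Hence, as $w\to\infty$,
\begin{equation}\label{eq:order}
g_{a'}(w)-g_a(w)\sim
\begin{cases}\kappa\,w^{-2a}&\text{if }\kappa\ne0,\\ w^{-2a-1}&\text{if }\kappa=0.\end{cases}
\end{equation}
Let $i$ be the first index at which $\sigma$ and $\sigma'$ differ. Then $i<k$, both $i$-th legs have length at most $it$, and all later legs have length greater than $it$. By \eqref{eq:order}, the $i$-th term of $v_\sigma-v_{\sigma'}$ dominates the others at infinity. This proves the claim.

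Let $\Xi$ consist of the eigenvalues of all legs of all shapes, together with the zeros of all the differences $v_\sigma-v_{\sigma'}$, $\sigma\ne\sigma'$. Each difference has at most $2\ell$ zeros, so
\[
|\Xi|\le q\ell+q(q-1)\ell=\xi .
\]

\noindent
3. Let $\lambda\in\cE_\sigma(x|B)\setminus\Xi$, with eigenvector $\psi$ as in the definition of this set, and let $\sigma'\ne\sigma$. Let $\psi'$ agree with $\psi$ on $G_0$, and extend it to the legs of $\sigma'$ as in step 1. Then $\psi'|_B=0$. The eigenvalue equation holds at every vertex except possibly $x$. Since the degree of $x$ is unchanged,
\[
(H_{\sigma'}-\lambda)\psi'=\big(v_{\sigma'}(\lambda)-v_\sigma(\lambda)\big)\psi(x)\,\delta_x ,
\]
and the coefficient on the right is nonzero. Thus $\lambda\in\cT_{\sigma'}(x|B)$. Moreover, $\delta_x$ lies in the range of $H_{\sigma'}-\lambda$ and is therefore orthogonal to its kernel. Thus $\lambda\notin\cE_{\sigma'}(x|B)$.

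\smallskip\noindent
4. By step 3, the sets $\cE_\sigma(x|B)\setminus\Xi$ are pairwise disjoint, and each element of their union belongs to $\cT_{\sigma'}(x|B)$ for $q-1$ shapes $\sigma'$. Therefore
\[
(q-1)\sum_\sigma|\cE_\sigma(x|B)\setminus\Xi|\le\sum_{\sigma'}|\cT_{\sigma'}(x|B)| .
\]
Dividing by $q(q-1)$ and using $|\Xi|\le\xi$, we obtain (i).

\smallskip\noindent
5. By \eqref{eq:z}, $z_\sigma(\{x\})=|\cE_\sigma(x|\emptyset)|$. Let $\Sigma$ be the set of eigenvalues having an eigenvector that vanishes at $x$ and on the legs. This set does not depend on the shape, and $|\Sigma|\le n$. A multiple eigenvalue $\lambda\notin\Xi$ has an eigenvector vanishing at $x$, and by step 1 this vector vanishes on the legs, so $\lambda\in\Sigma$. Consequently, every element of $\cE_\sigma(x|\emptyset)\setminus(\Xi\cup\Sigma)$ is a simple eigenvalue of $H_\sigma$. By step 3 with $B=\emptyset$, each element of $\Sigma\setminus\Xi$ belongs to $\cE_\sigma(x|\emptyset)$ with probability at most $1/q$. This proves (ii).
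\end{proof}

\section{Applications}\label{sec:appl}

By Lemma \ref{lem:reduction}, it remains to prove the lower bounds on the number of simple eigenvalues in Theorems \ref{thm:main} and \ref{thm:tree}. In both models we take
\[
t_j:=\lceil j^{2/3}\rceil .
\]
Since $t_j=o(j)$, spiders of order $t_j$ are plentiful at the length scale $2^j$. At the same time, $t_j$ grows fast enough to keep the product $\Pi$ bounded. The smallest scale $j_0$ will be a large constant. The letters $c,C$ denote positive constants which may depend on $d$ and $p$, but not on $j_0$, $\kappa$, or the volume.

\subsection{Supercritical percolation}\label{subsec:perc}

We use the following known facts, valid for $d\ge2$ and $p_c<p<1$. Almost surely there is exactly one infinite cluster, and it contains a given vertex with probability $\theta>0$ \cite[Theorem 8.1]{Grimmett}. Large finite clusters are rare \cite[Theorems 8.18 and 8.21]{Grimmett}:
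\begin{equation}\label{eq:finite}
\PP\big(\text{the cluster of $x$ is finite and contains some $y$ with }\|x-y\|_\infty=r\big)\le Ce^{-cr}.
\end{equation}
Finally, by Antal and Pisztora \cite[Theorem 1.1]{AP}, there is an integer $\rho=\rho(d,p)\ge1$ such that the graph distance in $G_\omega$ satisfies
\begin{equation}\label{eq:AP}
\PP\big(\rho\|x-y\|_\infty<\dist(x,y)<\infty\big)\le Ce^{-c\|x-y\|_\infty}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
1. \emph{Cubes and slots.} We take $k=3$, so that $q_j\ge j^{4/3}$ and $\xi_j\le Cj^4$. Let $J$ be the largest integer with $(1+\rho)2^J\le L$, and suppose that $L$ is so large that $J>j_0+1$. For $j_0\le j\le J$, the \emph{cubes of level $j$} are the sets
\[
Q=2^ju+[0,2^j)^d\subseteq[0,2^J)^d,\qquad u\in\Z^d .
\]
For $j<J$, we write $Q^+$ for the cube of level $j+1$ containing $Q$. Put $r_j:=\lfloor2^{j/2}\rfloor$. The \emph{candidates} of $Q$ are the points
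\[
x=2^ju+(4r_jm,\,2^{j-1},\dots,2^{j-1}),\qquad m\in\Z,\quad 1\le m\le r_j/5 .
\]
The \emph{slot} of such a candidate is the box of lattice points
\[
W(x):=x+[-1,\ell_j+1]\times[-2,2]^{d-1}.
\]
If $j_0$ is large, $W(x)$ lies in $Q$ and in the interior of $x+[-r_j,r_j]^d$. Slots of the same level are therefore disjoint. The second coordinate of a candidate of level $j$ is an odd multiple of $2^{j-1}$, while that of a candidate of a higher level is an even multiple. Hence all slots are pairwise disjoint, and candidates $x$ of $Q$ and $x'$ of $Q^+$ satisfy
\begin{equation}\label{eq:spacing}
2^{j-1}\le\|x-x'\|_\infty\le2^{j+1}.
\end{equation}

\noindent
2. \emph{Spiders.} Let $x$ be a candidate of level $j$. To a shape $(a_1,a_2,a_3)$ of order $t_j$ we associate a configuration of the edges with both ends in $W(x)$. Its open edges are the edges with both ends on the surface of $W(x)$, the edge from $x$ to the surface vertex $x-e_1$, and the edges of the spider with center $x$ and legs
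\[
\{x+e_2+me_1\}_{0\le m<a_1},\qquad\{x-e_2+me_1\}_{0\le m<a_2},\qquad\{x+me_1\}_{1\le m\le a_3}.
\]
All other edges within the slot are closed. The legs lie in the interior of the slot, so they are pendant paths of $G_\omega$. The unused interior vertices are isolated, and their number does not depend on the shape. Since $d\ge2$, the surface is connected, so $x$ is connected to all of it. The $q_j$ configurations have the same number of open edges. They therefore have the same probability, which is at least $e^{-Ct_j}$ because $0<p<1$.

Call $x$ \emph{active} if one of these configurations occurs. Let $\cF$ be generated by the set of active candidates and the states of all edges not within an active slot. Because the slots are disjoint, the shapes are independent and uniform given $\cF$, as required in [H3]. Pendant paths affect neither the distances between candidates nor their membership in the infinite cluster, so these data are $\cF$-measurable.

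\smallskip\noindent
3. \emph{Choice of the centers.} Call $Q$ \emph{occupied} if it has an active candidate in the infinite cluster, and let $x_Q$ be the first such candidate.

For a candidate $x$ of level $j$, consider the event that the surface of $W(x)$ is joined to the boundary of $x+[-r_j,r_j]^d$ by an open path in this box that uses no edge within $W(x)$. This event occurs whenever $x$ is in the infinite cluster, and it is independent of the edges within the slot. Thus, with probability at least $\theta e^{-Ct_j}$, the candidate $x$ is active and is joined within its box to the boundary of the box. The boxes of the different candidates of $Q$ are disjoint. By independence and \eqref{eq:finite},
\begin{equation}\label{eq:occupied}
\PP(Q\text{ is not occupied})\le\exp\big(-\theta e^{-Ct_j}\lfloor r_j/5\rfloor\big)+Cr_je^{-cr_j}.
\end{equation}

Call a cube $Q$ of level $j<J$ \emph{linked} if $Q$ and $Q^+$ are occupied and
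\begin{equation}\label{eq:linked}
\dist(x_Q,x_{Q^+})\le2\rho\,2^j
\end{equation}
in $G_\omega$. By the choice of $J$, a path of this length from $x_Q$ stays in $\Lambda_L$, so \eqref{eq:linked} then holds in $G_L$ as well. Uniqueness of the infinite cluster, \eqref{eq:AP}, \eqref{eq:spacing}, and a union bound over pairs of candidates give
\begin{equation}\label{eq:notlinked}
\PP(Q\text{ and }Q^+\text{ are occupied, but $Q$ is not linked})\le C2^je^{-c2^j}.
\end{equation}

The cube of level $J$ is called \emph{good} if it is occupied. A cube $Q$ of lower level is called good if it is linked and $Q^+$ is good. We define the $\cF$-measurable sets
\[
B_j:=\{x_Q:\ Q\text{ is a good cube of level }j\}.
\]
They satisfy (a) and (c) of [H3], and $|B_j|\le2^{d(J-j)}$. The right sides of \eqref{eq:occupied} and \eqref{eq:notlinked} are summable in $j$, and a cube of level $j_0$ lies in exactly one cube of each level. For $j_0$ large it is therefore good with probability at least $1/2$, whatever the value of $J$. Hence
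\begin{equation}\label{eq:manygood}
\E|B_{j_0}|\ge\tfrac12\,2^{d(J-j_0)} .
\end{equation}

\noindent
4. \emph{Matching.} Let $j<J$. Divide the good cubes $2^ju+[0,2^j)^d$ of level $j$ into $K:=(2\rho+4)^d$ classes, according to the residue of $u$ modulo $2\rho+4$. If $Q\neq \widetilde Q$ belong to the same class, then
\[
\dist(x_Q,x_{\widetilde Q^+})\ge\|x_Q-x_{\widetilde Q^+}\|_\infty\ge(2\rho+4)2^j-2^j-2^{j+1}>2\rho\,2^j .
\]
By \eqref{eq:linked} and Lemma \ref{lem:matched}(i), the centers of each class are matched to $B_{j+1}$ by $x_Q\mapsto x_{Q^+}$. Thus (b) holds with $K_j=K$. Since $\sum_j1/q_j<\infty$, we have $\Pi\le2$ for $j_0$ large.

\smallskip\noindent
5. \emph{Conclusion.} Apply Lemma \ref{lem:counting} to the largest class of level $j_0$. By \eqref{eq:spacing}, this gives $z(B_{j_0+1})\ge2^{j_0-1}|B_{j_0}|/K$. Theorem \ref{thm:abstract} with $i=j_0+1$, together with \eqref{eq:manygood}, now yields
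\[
\E\, s(G_L)\ge2^{d(J-j_0)}\Big[\frac{2^{j_0}}{8K}-\sum_{j>j_0}\xi_j2^{-d(j-j_0)}\Big]-\frac{|\Lambda_L|}{q_J}.
\]
The sum in the bracket is at most $Cj_0^4$. We fix $j_0=j_0(d,p)$ so large that the earlier requirements are met and the bracket is at least $1$. Since $2^J>L/(2+2\rho)$, and $q_J\to\infty$ as $L\to\infty$, part (i) holds with
\[
\gamma=\big(2^{j_0+2}(1+\rho)\big)^{-d}.
\]
Part (ii) follows from Lemma \ref{lem:reduction}.
\end{proof}

\subsection{The uniform random tree}\label{subsec:tree}

For trees, dyadic intervals in the depth-first order take the place of the cubes. We recall the standard encoding, for which we refer to \cite{Janson}.

A word $(y_1,\dots,y_m)$ of nonnegative integers is a \emph{code} if $\sum_{i\le l}(y_i-1)$ is nonnegative for $l<m$ and equals $-1$ for $l=m$. Listing the numbers of children in depth-first order is a bijection between rooted ordered trees and codes. Let $(Y_1,\dots,Y_n)$ be independent Poisson$(1)$ variables conditioned to have sum $n-1$. Exactly one cyclic rotation of this word is a code, and the tree that it encodes has, up to isomorphism, the law of $T_n$. We identify its vertices with the positions $v\in\Z/n\Z$, so that $v$ has $Y_v$ children. We need three facts.
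\begin{itemize}
\item[(T1)] The subtree formed by $v$ and its descendants is a cyclic interval starting at $v$. If a block $(Y_v,\dots,Y_{v+m-1})$ with $m<n$ is a code, then it encodes this subtree. Indeed, such a block cannot run past the end of the code of the whole tree, because the sum of the $y_i-1$ over any nonempty suffix of a code is negative.
\item[(T2)] The expectation of a nonnegative function of at most $n/2$ of the $Y_v$ is at most $C$ times its expectation for unconditioned variables. Indeed, a Poisson variable of mean at least $n/2$ takes each value with probability at most $Cn^{-1/2}$, while one of mean $n$ equals $n-1$ with probability at least $cn^{-1/2}$.
\item[(T3)] An infinite sequence of unconditioned variables begins with the code of a Poisson$(1)$ Galton--Watson tree. This tree has height at least $h$ with probability $(2+o(1))/h$, by Kolmogorov's estimate \cite[Chapter I]{AN}. It has exactly $m$ vertices with probability $e^{-m}m^{m-1}/m!=O(m^{-3/2})$. For large $h$, it therefore has height at least $h$ and at most $h^4$ vertices with probability at least $1/h$.
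\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
1. \emph{Spiders.} We take $k=5$, so that $q_j\ge j^{8/3}$ and $\xi_j\le Cj^6$. The code of a spider of shape $(a_1,\dots,a_5)$ and order $t$, rooted at its center, is the word
\begin{equation}\label{eq:word}
(5,\ 1^{a_1-1},0,\ \dots,\ 1^{a_5-1},0)
\end{equation}
of length $1+25t$, where $1^m$ stands for $m$ ones. Call $v$ a \emph{center of order $t$} if such a word, of length less than $n$, starts at $v$. By (T1), $v$ is then the center of a spider in the tree.

The letter $5$ occurs in \eqref{eq:word} only in the first position. Hence the blocks of distinct centers are disjoint, and changing the shape in one block changes neither the set of centers nor their orders. Such a change only permutes letters, so it preserves the probability of the word. It also leaves the tree outside the legs unchanged. Let $\cF$ be generated by the centers, their orders, and the letters outside their blocks. Given $\cF$, the shapes are then independent and uniform, as required in [H3].

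\smallskip\noindent
2. \emph{Intervals and hulls.} Choose $J$ with $n/4<2^J\le n/2$, and suppose that $5\le j_0<J$. For $j_0\le j\le J$, the \emph{intervals of level $j$} are the $2^{J-j}$ dyadic subintervals of $\{1,\dots,2^J\}$ of length $2^j$. We write $I^+$ for the interval of level $j+1$ containing $I$. The \emph{hull} $[I]$ is the smallest subtree containing $I$.

A vertex $v$ divides $\Z/n\Z$ into at most $Y_v+2$ cyclic intervals, namely $\{v\}$ and the components of the tree with $v$ removed. We have $v\in[I]$ if and only if $I$ meets two of these pieces. In that case $I$ contains two consecutive positions lying in different pieces, and there are at most $Y_v+2$ such pairs. Thus
\begin{equation}\label{eq:hulls}
\#\{I\text{ of level }j:\ v\in[I]\}\le Y_v+2 .
\end{equation}

Call $I$ of level $j$ \emph{light} if $Y_v\le j$ for all $v\in[I]$. This property is $\cF$-measurable, because a vertex with $Y_v>5$ lies outside all the blocks \eqref{eq:word} and its pieces do not depend on the shapes. By \eqref{eq:hulls} and (T2),
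\begin{equation}\label{eq:light}
\E\,\#\{I\text{ of level $j$ that are not light}\}\le\sum_v\E\big[(Y_v+2)\mathbf 1_{Y_v>j}\big]\le Cn4^{-j}.
\end{equation}

The light intervals of level $j$ can be colored with $j+2$ colors so that intervals of the same color have disjoint hulls. To see this, color them greedily, in order of increasing distance of the hull from the root. Every earlier hull that meets the current one contains the vertex of the current hull closest to the root. By \eqref{eq:hulls}, there are at most $j+1$ such hulls.

\smallskip\noindent
3. \emph{Choice of the centers and matching.} Call $I$ of level $j$ \emph{occupied} if it contains a center of order $t_j$, and let $x_I$ be the first one. Dividing $I$ into blocks of length $1+25t_j$ and using (T2), we find
\begin{equation}\label{eq:occupied-tree}
\PP(I\text{ is not occupied})\le C\exp\Big(-e^{-Ct_j}\Big\lfloor\frac{2^j}{1+25t_j}\Big\rfloor\Big)=:\epsilon_j ,
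\end{equation}
and $\sum_j\epsilon_j<\infty$. Call $I$ \emph{good} if it and all the dyadic intervals containing it are occupied and light. Set
\[
B_j:=\{x_I:\ I\text{ is a good interval of level }j\}.
\]
These sets are $\cF$-measurable, they satisfy (a) and (c), and $|B_j|\le2^{J-j}$.

For $j<J$, classify the good intervals $I$ of level $j$ by the color of $I^+$ and by whether $I$ is the left or the right half of $I^+$. The path from $x_I$ to $x_{I^+}$ lies in $[I^+]$, so within one class these paths are vertex-disjoint. By Lemma \ref{lem:matched}(ii), condition (b) holds with $K_j=2(j+3)$. Since $\sum_jK_j/q_j<\infty$, we have $\Pi\le2$ for $j_0$ large.

\smallskip\noindent
4. \emph{The smallest scale.} Let $h:=\lfloor2^{j_0/6}\rfloor$. Call an interval of level $j_0$ \emph{tall} if it contains two vertices at distance at least $h$ in the tree. Every interval of level $j_0$ contains $h^2$ disjoint blocks of length $h^4$. By (T1)--(T3), it fails to be tall with probability at most $C(1-1/h)^{h^2}\le Ce^{-h}$. Together with \eqref{eq:light} and \eqref{eq:occupied-tree}, this shows that the expected proportion of intervals of level $j_0$ that are not both good and tall is at most
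\[
Ce^{-h}+\sum_{j\ge j_0}\big(\epsilon_j+C2^{-j}\big).
\]
For $j_0$ large, this is at most $1/2$.

In each good tall interval $I$, choose a vertex $y_I$ with $\dist(y_I,x_I)\ge h/2$, and keep only the intervals of the most frequent color. By Lemma \ref{lem:matched}(ii), the corresponding vertices $y_I$ are matched to $B_{j_0}$ by $y_I\mapsto x_I$. These choices may depend on the shapes, since we use them only in the deterministic Lemma \ref{lem:counting}. That lemma gives
\[
\E\, z(B_{j_0})\ge\frac h2\cdot\frac{1}{j_0+2}\cdot\frac{2^{J-j_0}}{2}.
\]

\noindent
5. \emph{Conclusion.} Theorem \ref{thm:abstract} with $i=j_0$ yields
\[
\E\, s(T_n)\ge2^{J-j_0}\Big[\frac{h}{8(j_0+2)}-Cj_0^6\Big]-\frac n{q_J}.
\]
Fix $j_0$ so large that the earlier requirements are met and the bracket is at least $1$. Letting $n\to\infty$ proves the first assertion with $\gamma'=2^{-j_0-2}$. The second follows from Lemma \ref{lem:reduction}.
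\end{proof}

\subsection{The threshold and finitely supported eigenfunctions}\label{subsec:cor}

\begin{corollary}\label{cor:threshold}
Consider the model {\rm[H1]}.
\begin{itemize}
\item[(i)] If $p<p_c$, then $\mu_p$ is purely atomic and $\E\, s(G_L)=o(|\Lambda_L|)$.
\item[(ii)] If $p_c<p\le1$, then $\mu_p^{\rm c}\ne0$. Moreover, almost surely there is a nonzero square-summable function on the infinite cluster that is orthogonal to every finitely supported eigenfunction of $H_{G_\omega}$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\mathcal S$ be the countable set of eigenvalues of all finite principal submatrices of all realizations of $H_{G_\omega}$. It contains the eigenvalue of every finitely supported eigenfunction. For $p<p_c$ all clusters are finite, so $\mu_p(\mathcal S)=1$, as is well known. The second assertion of (i) then follows from Lemma \ref{lem:reduction}.

For $p_c<p<1$ we have $\mu_p^{\rm c}\neq0$ by Theorem \ref{thm:main}, and $\mu_1$ is absolutely continuous. In either case $\mu_p(\R\setminus\mathcal S)>0$. The projection $\mathbf 1_{\R\setminus\mathcal S}(H_{G_\omega})$ is therefore nonzero with positive probability, and hence almost surely, by ergodicity. Its range is orthogonal to all finitely supported eigenfunctions. In particular, it consists of functions that vanish on the finite clusters.
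\end{proof}

\section{Extensions and limitations}\label{sec:ext}

\subsection{Features of the model used in the proof}

Beyond the hyperfiniteness needed in Lemma \ref{lem:reduction}, the two applications rest on three properties.
\begin{itemize}
\item[(P1)] \textbf{Finite range without cancellation.} The matrix element $\langle\delta_y,H^m\delta_x\rangle$ vanishes for $m<\dist(x,y)$, and does not vanish for $m=\dist(x,y)$.
\item[(P2)] \textbf{Single-site randomness.} The sites selected at scale $j$ carry pendant graphs with $q_j$ distinct, equally likely responses.
\item[(P3)] \textbf{A hierarchy of matchings.} These sites split into $K_j$ sets matched to the next scale, with $\sum_jK_j/q_j<\infty$. At the smallest scale, the lengths of the matching paths outweigh the errors $\xi_j$.
\end{itemize}
Planarity plays no role, because in (P3) each site is matched to a site at its own scale. A constant dilution then makes the optimal matching unique.

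\subsection{Remaining questions}

The counting lemma counts zeros on the whole real line, so our argument does not locate the continuous part. We do not know whether $\mu_p^{\rm c}$ is supported on the entire spectrum, or whether it has an absolutely continuous component. Nor do we know whether $s(G_L)/|\Lambda_L|$ converges in probability. By Lemma \ref{lem:reduction} a limit could not exceed $\mu_p^{\rm c}(\R)$ in expectation, and it is natural to ask whether the two are equal.

\appendix

\section{Proof of the counting lemma (Lemma \ref{lem:counting})}\label{app:counting}

The bordered matrix used below is Rosenbrock's system matrix from linear control theory \cite{Rosenbrock}, where the term transmission zero also originates. The computation of a degree from a shortest matching follows \cite{KS,BSV}. For our purposes it is essential to form the matrix on $Z(B)$, so that the bound involves $z(B)$ and not the number of vertices.

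\begin{proof}[Proof of Lemma \ref{lem:counting}]
1. We may assume $X\ne\emptyset$. Let $Z=Z(B)$, let $P$ be the orthogonal projection onto $Z$, and let $H_Z$ be the restriction of $H$ to $Z$. The projection $P$ commutes with $H$. Since $\delta_b\in Z$, we also have $(P\psi)(b)=\psi(b)$ for all $b\in B$ and all $\psi$. Define $S:\R^X\to Z$ and $R:Z\to\R^X$ by
\[
Se_x:=P\delta_x,\qquad(R\varphi)_y:=\varphi(\beta(y)),
\]
where $(e_x)_{x\in X}$ is the standard basis, and set
\[
M(w):=\begin{pmatrix}w-H_Z&S\\ R&0\end{pmatrix}.
\]
For $w$ outside the spectrum of $H$, the Schur complement formula gives
\begin{equation}\label{eq:schur}
\det M(w)=(-1)^{|X|}\det(w-H_Z)\det\Gamma(w),
\end{equation}
where $\Gamma(w)=R(w-H_Z)^{-1}S$ has the entries
\[
\Gamma_{y,x}(w)=\langle\delta_{\beta(y)},(w-H)^{-1}\delta_x\rangle,\qquad x,y\in X .
\]

\noindent
2. By \eqref{eq:H}, the matrix element $\langle\delta_b,H^m\delta_x\rangle$ vanishes for $m<\dist(x,b)$. For $m=\dist(x,b)$, it equals the number of shortest paths from $x$ to $b$. By the Neumann series, $\Gamma_{y,x}(w)$ is thus asymptotic to a positive multiple of $w^{-1-\dist(x,\beta(y))}$ as $w\to\infty$, and it vanishes identically if this distance is infinite. In view of \eqref{eq:matched}, the identity permutation strictly dominates in the expansion of $\det\Gamma$. Hence, for some $c>0$,
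\[
\det\Gamma(w)\sim c\,w^{-D},\qquad D:=\sum_{x\in X}\big(1+\dist(x,\beta(x))\big).
\]
By \eqref{eq:schur}, $\det M(w)$ is a nonzero polynomial of degree exactly $z(B)-D$.

\smallskip\noindent
3. Suppose that $\lambda\in\cT(x|B)$, so that $(H-\lambda)\psi=\delta_x$ and $\psi|_B=0$ for some $\psi$. Then
\[
(\lambda-H_Z)P\psi+Se_x=0,\qquad RP\psi=0 ,
\]
which means that $(P\psi,e_x)\in\ker M(\lambda)$. For fixed $\lambda$, the vectors obtained from different $x$ are linearly independent, as their second components show. The order of the zero of $\det M$ at $\lambda$ is at least $\dim\ker M(\lambda)$, and therefore at least $\#\{x\in X:\lambda\in\cT(x|B)\}$. Summing over $\lambda$, we conclude that
\[
\sum_{x\in X}|\cT(x|B)|\le z(B)-D ,
\]
which is \eqref{eq:counting}.
\end{proof}

\end{document}
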